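\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Prop}{Proposition}[subsection]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Theorem}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Zb}{\overline{\ZZ}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Compact Shimura varieties of large dimension are of general type}
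\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quotient of a bounded symmetric domain by an irreducible cocompact arithmetic lattice is of general type as soon as its dimension exceeds an absolute constant. No level structure is imposed. This applies to compact ball quotients, to quaternionic Shimura varieties and to period spaces of Hodge structures of K3 type with real multiplication.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a bounded symmetric domain of dimension $N$ and let $\Gamma\subset\Aut(D)$ be an irreducible arithmetic lattice, defined over a totally real number field $F$ of degree $d$. The quotient $X=\Gamma\backslash D$ is a normal quasi-projective variety. We call it of general type if a smooth projective model is. This always holds after passing to a suitable subgroup of finite index (Tai, Mumford \cite{Mu}). The problem is thus about large groups $\Gamma$, for which $X$ can be rational.

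In the classical series, general type sets in once the dimension is large. Tai \cite{Ta} proved this for the moduli spaces of principally polarized Abelian varieties and Tsuyumine \cite{Ts} for Hilbert modular varieties. After work of Gritsenko, Hulek and Sankaran \cite{GHS}, Ma \cite{Ma} proved it for all lattices of signature $(2,N)$ over $\ZZ$ with $N\ge108$. Ball quotients over imaginary quadratic fields are studied in \cite{Mae} and \cite{HMY}. For quaternion division algebras, the case of totally indefinite algebras and $N>6$ is noted in \cite[Question 9.3]{Q}, where the problem is raised for algebras which ramify at some real places.

Is there one bound which works for all domains and all fields? We show that there is, provided that $X$ is compact.

\begin{Theorem}\label{Main}
There is an absolute constant $C_0$ with the following property. Let $D$ be a bounded symmetric domain of dimension $N\ge3$ and let $\Gamma\subset\Aut(D)$ be an irreducible cocompact arithmetic lattice, defined over a field of degree $d$. If $N+d\ge C_0$, then $\Gamma\backslash D$ is of general type.
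\end{Theorem}

Here, $\Aut(D)$ is the full group of biholomorphic maps. The lattice $\Gamma$ may be maximal, and the exceptional domains are allowed. We do not compute $C_0$, and we do not treat quotients with cusps.

The difficulty is that the singularities of $X$ do not become canonical in large dimension. For instance, let $F=\QQ(\cos 2\pi/r)$ with $r\ge7$ and let $\alpha\in F$ be positive at exactly one real place. The unitary group of $-\alpha|z_0|^2+|z_1|^2+\dots+|z_N|^2$ over $\ZZ[\zeta_r]$ is a cocompact lattice. It contains reflections, and it contains an element with an isolated fixed point and Reid--Tai sum $N/r$.

We single out three special cases, which follow at once from Theorem \ref{Main}.

\begin{Theorem}
There is an absolute constant $C$ such that the following hold.

\emph{(i)} Every compact arithmetic quotient of the complex ball of dimension $N\ge C$ is of general type. In particular, its graded ring of automorphic forms is not a polynomial ring.

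\emph{(ii)} Every compact quaternionic Shimura variety of dimension at least $C$ is of general type, whatever the ramification of the algebra at infinity.

\emph{(iii)} Let $F\neq\QQ$ and let $T$ be a quadratic space over $F$ of dimension $m\ge5$, of signature $(2,m-2)$ at one real place and negative definite at the others. If $\dim_\QQ T\ge C$, then every arithmetic quotient of the domain of Hodge structures of K3 type on $T$ with real multiplication by $F$ is of general type.
\end{Theorem}

The proof uses no volume formula. As in \cite{Ta}, \cite{GHS} and \cite{Ma}, we count the conditions which the fixed loci impose on pluricanonical forms. We bound their number by the volume of tubes around these loci, using singular metrics in the spirit of Hwang--To \cite{HT} and Bakker--Tsimerman \cite{BT}. To see that the tubes are small, we enlarge them and show that even the enlarged tubes overlap very little. The idea of this enlargement, and of combining it with Breuillard's height gap theorem \cite{Br}, is due to Fr\c{a}czyk, Hurtado and Raimbault \cite{FHR}, who apply it to the thin part of quotients of a fixed symmetric space. The main work here is to bound the overlaps uniformly in the dimension, by comparing the Galois conjugates of a torsion element at the different real places of $F$.

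The paper is organized as follows. In Section \ref{SecJunior} we isolate the torsion elements which obstruct the extension of pluricanonical forms and we study their eigenvalues. Section \ref{SecCriterion} reduces Theorem \ref{Main} to a counting problem. This problem is solved in Section \ref{SecCount}.

Throughout, $c$ and $C$ denote positive absolute constants which may change from line to line. We put $\ee(\theta)=\exp(2\pi i\theta)$, we write $|\theta|$ for the distance from $\theta\in\RR/\ZZ$ to $0$, and $\varphi$ is Euler's function.

\section{Arithmetic lattices and their junior elements}\label{SecJunior}

\subsection{Splitting over the real places}\label{SecSetup}
Let $D$ and $\Gamma$ be as in Theorem \ref{Main}. There are an absolutely simple Lie algebra $\fg$ over $F$ and a set $\Sigma$ of $k\ge1$ real places such that $D=\prod_{\sigma\in\Sigma}D_\sigma$, where $\Aut(D_\sigma)$ has Lie algebra $\fg_\sigma=\fg\otimes_{F,\sigma}\RR$. For $\sigma\notin\Sigma$ the algebra $\fg_\sigma$ is compact. Let $\Gamma_0\subset\Gamma$ be the subgroup which preserves each factor. It acts $F$-linearly on $\fg$ and preserves a lattice (see \cite{Bo}), and its traces on $\fg$ generate $F$ (see \cite{Vi}). Its elements are semisimple, because $\Gamma$ is cocompact.

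We say that we are in the \emph{classical case} if $\fg$ has rank at least $9$. Then we identify $\fg\otimes_F\Qb$ with the Lie algebra of $G=\mathrm{SL}_n$, $\mathrm{O}_n$ or $\mathrm{Sp}_n$. In the remaining \emph{small case} we put $G=\Aut(\fg)\subset\GL_n$ with $n=\dim\fg\le136$. In both cases $N\le dn^2$.

Let $\Gamma_1\subset\Gamma_0$ consist of the elements induced by $G(\Qb)$. It has index at most $2$, and it equals $\Gamma_0$ unless $G=\mathrm{SL}_n$. Let $G'\subset\GL_n(\Qb)$ be generated by $G(\Qb)$ and the roots of unity, and let $\tG\subset G'$ be the preimage of $\Gamma_1$. The group $\tG$ is bounded at every finite place, hence
\begin{equation}\label{Integral}
\text{all elements of the ring $\Zb[\tG]\subset\mathrm{Mat}_n(\Qb)$ have integral eigenvalues.}
\end{equation}

An embedding $\tau:\Qb\to\CC$ is \emph{indefinite} if $\tau|_F\in\Sigma$, and \emph{definite} otherwise. The proportion of indefinite embeddings is $k/d$. For definite $\tau$, the group $\tau(\tG)$ preserves a positive definite Hermitian form.

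Let $\tau$ lie over $\sigma\in\Sigma$ and let $U_\tau\subset\mathrm{U}(1)\cdot G(\CC)$ be the preimage of $\Aut(D_\sigma)$. A point $x\in D_\sigma$ defines a Hodge decomposition $\CC^n=\bigoplus V^j$, with at most three consecutive levels $j$, and a positive definite Hodge metric. Both are preserved by the stabilizer $K_x\subset U_\tau$, and the form $\sum(-1)^j\|v^j\|^2$ does not depend on $x$. We have $U_\tau=K_x\exp\fp_x$, where the tangent space $\fp_x$ consists of operators $A=\vartheta+\vartheta^*$ with $\vartheta$ lowering the level by one. On endomorphisms, $\|\cdot\|$ is the Hilbert--Schmidt norm.

In the classical case there is also a central simple algebra $\cA\supset\fg$ of degree $n$ over a field $L$, with $\cA\otimes_L\Qb=\mathrm{Mat}_n(\Qb)$, on which $\Gamma_1$ acts by inner automorphisms (see \cite[\S26]{KMRT}). Here $L$ is a CM quadratic extension of $F$ if $G=\mathrm{SL}_n$, and $L=F$ otherwise. Suppose that $\gamma\in\Gamma_1$ has finite order and that its lifts have an eigenvalue of multiplicity greater than $n/2$. The lift $g\in\tG$ for which this eigenvalue is $1$ is the \emph{normalized lift} of $\gamma$. It lies in $\cA$, because the corresponding eigenvalue of a representative of $\gamma$ in $\cA^*$ is Galois invariant over $L$.

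\subsection{Junior elements}
Let $\gamma\in\Gamma$ have a fixed point. Its fixed locus $\Fix(\gamma)\subset D$ is connected. Write its eigenvalues on the tangent space at a fixed point as $\ee(a_1),\dots,\ee(a_N)$ with $0\le a_i<1$ and put $\age(\gamma)=\sum a_i$. We call $\gamma$ \emph{junior} if $0<\age(\gamma)<1$.

\begin{Lemma}
Every junior element lies in $\Gamma_1$.
\end{Lemma}

\begin{proof}
If $\gamma$ preserves one factor of $D$, then conjugation by $\gamma$ preserves the traces of the elements of $\Gamma_0$. These generate $F$, so $\gamma$ preserves all factors. A cycle of $j$ factors of dimension $\delta$ contributes at least $\delta(j-1)/2$ to the age. Since $N\ge3$, an element outside $\Gamma_0$ is not junior.

An element of $\Gamma_0\setminus\Gamma_1$ with a fixed point acts on a factor of $p\times p$ matrices, $p\ge5$. Up to conjugation it acts as $Z\mapsto uZ^t$ with $u$ diagonal. It therefore has $p(p-1)/2$ pairs of opposite eigenvalues, and each pair contributes at least $1/2$.
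\end{proof}

The next lemma is a variant of the Reid--Tai criterion (cf.\ \cite{Ta}, \cite{We}). Let $\Gamma'\subset\Gamma_1$ be a torsion-free subgroup of finite index which is normal in $\Gamma$. Then $X'=\Gamma'\backslash D$ is a projective manifold with ample canonical bundle $K$.

\begin{Lemma}\label{ReidTai}
Assume that the tangent eigenvalues of all junior elements have order at most $R$. Assume that for some $m>0$ there is a non-zero $f\in H^0(X',mK)$ vanishing to order at least $2Rm$ at every fixed point of a junior element. Then $X$ is of general type.
\end{Lemma}

\begin{proof}
Replacing $f$ by its norm under $\Gamma/\Gamma'$, we may assume that $f$ is $\Gamma$-invariant. If $h$ is an invariant section of $jmK$, then $f^jh$ has weight $l=2jm$ and vanishes to order $Rl$ at the points in question. The space of these products has dimension of order $j^N$. So it suffices to show that an invariant form $\eta$ of weight $l$ with this vanishing is regular on a resolution $Y$ of $X$.

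Let $E\subset Y$ be a prime divisor. Let $E'$ be a divisor above $E$ on the normalization of $Y$ in $\CC(X')$, with ramification index $e$. We have to show that $\eta$ vanishes to order $l(e-1)$ along $E'$, and we may assume $e>1$. Near a general point of $E'$ choose an equation $t$ of $E'$ which a generator of the inertia group multiplies by $\ee(1/e)$. This generator comes from an element $\gamma\ne1$ of $\Gamma$ fixing the image point in $D$. Eigencoordinates $z_i$ for $\gamma$ at that point pull back to multiples of $t^{ea_i}$. Hence $(dz_1\wedge\dots\wedge dz_N)^l$ has order at least $l(e\age(\gamma)-1)$.

This suffices if $\age(\gamma)\ge1$. Otherwise the coefficient of $\eta$ lies in the $Rl$-th power of the ideal $(z_i\mid a_i>0)$. These $a_i$ are at least $1/R$, so the coefficient has order at least $le$.
\end{proof}

\subsection{The eigenvalues of a junior element}
An eigenvalue of a torsion element on $\fg$ has degree at most $dn^2$ over $\QQ$. Since $r\le2\varphi(r)^2$, its order $r$ satisfies
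\begin{equation}\label{Order}
r\le2d^2n^4.
\end{equation}

\begin{Lemma}\label{Eigen}
Let $\gamma$ be junior.

\emph{(i)} If $\gamma$ has an eigenvalue of order $r>1$ on $\fg$, then $k^2\le8d(1+\log_2r)$.

\emph{(ii)} In the classical case let $\ee(\theta_1),\dots,\ee(\theta_n)$ be the eigenvalues of a lift of $\gamma$ at an indefinite embedding. Then $\sum_j|\theta_j-\theta|\le6$ for some $\theta\in\RR/\ZZ$.
\end{Lemma}

\begin{proof}
(i) At least $k/2$ places $\sigma\in\Sigma$ contribute at most $2/k$ to the age. We have $\fg_\sigma\otimes\CC=\fp^+\oplus[\fp^+,\fp^-]\oplus\fp^-$, where $\fp^+$ is the holomorphic tangent space. So at such a place all eigenvalues on $\fg$ are of the form $\ee(\theta)$ with $|\theta|\le2/k$. There are at most $4r/k$ primitive $r$-th roots of unity of this form. Comparing proportions of conjugates gives $k/2d\le4r/(k\varphi(r))$. Finally, $r/\varphi(r)\le1+\log_2r$.

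(ii) We go through the real forms. For $\mathrm{SU}(p,q)$ denote the angles on the two Hodge components by $\alpha_i$ and $\beta_j$. Then $\sum_{i,j}|\alpha_i-\beta_j|<1$. Number them so that $|\alpha_1-\beta_1|$ is the smallest term and take $\theta=\beta_1$. The sum in (ii) is then at most $3$.

For $\mathrm{O}(2,n-2)$ the tangent space is $\mathrm{Hom}(V^1,V^0)$ and $\dim V^{\pm1}=1$. Take for $\theta$ the angle on $V^1$.

For $\mathrm{Sp}_{2p}(\RR)$ and $\mathrm{SO}^*(2p)$, $p\ge9$, a lift in $G$ has angles $\pm\alpha_1,\dots,\pm\alpha_p$ with $\sum_{i<j}|\alpha_i+\alpha_j|<1$. Add the inequalities
\[
|2\alpha_1|\le|\alpha_1+\alpha_i|+|\alpha_1+\alpha_j|+|\alpha_i+\alpha_j|
\]
over $\lfloor(p-1)/2\rfloor$ disjoint pairs of indices $i,j>1$. This gives $|2\alpha_1|\le3/p$, and $\theta=\alpha_1$ works.
\end{proof}

\section{A criterion for general type}\label{SecCriterion}

\subsection{Statement of the criterion}
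Consider a non-scalar element $g\in G'$ such that $\tau(g)\in U_\tau$ for all indefinite $\tau$. The $\tau(g)$ induce a finite set $\Omega_g$ of automorphisms of $D$, each acting on one factor only. We call $g$ \emph{elliptic} if the common fixed locus $Z_g$ of $\Omega_g$ is non-empty. Then $Z_g\ne D$ is a connected, totally geodesic complex submanifold. The \emph{size} of $g$ is $4|\Omega_g|\rk(g-1)$. For example, a lift $g$ of a junior element $\gamma$ is elliptic, with $|\Omega_g|=k$ and $Z_g=\Fix(\gamma)$.

For each element of $\Omega_g$ choose one $\tau$ which induces it. Given $x\in D$, write $\tau(g)=u\exp A$ with $u\in K_x$ and $A\in\fp_x$. Define
\[
S_g(x)=\sum_{\Omega_g}\|\sinh A\|^2 .
\]
This does not depend on the choices, since two embeddings over the same place define isomorphic or dual representations. The function $S_g$ is real analytic, vanishes exactly on $Z_g$, and is compatible with conjugation by $\Gamma_1$. For every indefinite $\tau$, the operator norms at $x$ satisfy
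\begin{equation}\label{OpNorm}
\|\tau(g)^{\pm1}\|_{\mathrm{op}}\le1+2\sqrt{S_g(x)}.
\end{equation}

\begin{Thm}\label{Criterion}
There are absolute constants $c_1>0$ and $C_1\ge1$ with the following property. Let $\cG$ be a finite union of $\Gamma_1$-conjugacy classes of elliptic elements of size at most $b$. Let $R$ be a positive integer, let $s\ge1$ and put $M=C_1e^{4s}(Rb)^{10}$. Assume:

\emph{(a)} For every junior $\gamma$, the tangent eigenvalues have order at most $R$, and $\Fix(\gamma)\subset Z_g$ for some $g\in\cG$.

\emph{(b)} For every $x\in D$, the set $\cG(x,M)=\{g\in\cG\mid S_g(x)\le M\}$ has fewer than $e^{c_1ns}$ elements.

Then $X$ is of general type.
\end{Thm}

We prove this in Section \ref{SecProofCriterion}, after studying the function $S_g$.

\subsection{The displacement function}
Give each $D_\sigma$ the metric $\tr A^2$. The sectional curvatures of $D$ lie in $[-4,0]$. The Ricci tensor is $-1/2$ times the Killing form, and the Killing form is $2n$, $n-2$, $n+2$ or $1$ times the trace form. In the last case $n\le136$. Thus
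\begin{equation}\label{Ricci}
-\mathrm{Ric}(v,v)\ge cn\quad\text{for every unit vector } v.
\end{equation}
Let $\omega$ be the invariant Chern form of $K$ and put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Fix an elliptic element $g$ of size at most $b$ and write $S=S_g$.

\begin{Lemma}\label{Displacement}
\emph{(i)} If $\mathrm{dist}(x,y)\le s$, then $S(y)\le e^{4s}(b+2S(x))$.

\emph{(ii)} We have $0\le\varepsilon\,dd^cS\le(b+2S)\,\omega$ for an absolute constant $\varepsilon\in(0,1]$.

\emph{(iii)} We have $dS\wedge d^cS\le\kappa(S)\,dd^cS$, where $\kappa(S)=S+S^2/4$ for $S\le20b$ and $\kappa(S)=9S/10$ for $S>20b$.
\end{Lemma}

\begin{proof}
Let $y$ be the tuple of the endomorphisms $\tau(g)-1$, indexed by $\Omega_g$. Decompose it at $x$ as $y=\sum_{j=-2}^2y^j$ and put $q_j=\|y^j\|^2$. The odd part of $u\exp A$ is $u\sinh A$. Its components of level $\pm2$ are those of $u(\cosh A-1)$, and $0\le\cosh a-1\le\frac12\sinh^2a$ for real $a$. Hence
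\[
q_1+q_{-1}=S,\qquad q_2+q_{-2}\le S^2/4 .
\]
The number $b_0=\sum(-1)^jq_j$ is independent of $x$. Evaluating it on $Z_g$ gives $0\le b_0\le b$. So $\|y\|^2=b_0+2S$.

For $A\in\fp_x$, the squared norm of $y$ at the point $\exp(A)x$ is $\|\exp(-\mathrm{ad}A)y\|^2$. This gives (i). Now put $A=z\vartheta+\bar z\vartheta^*$ and $T=\mathrm{ad}\,\vartheta$. Expanding to second order in $z$, we find in the direction $\vartheta$
\[
\partial S=-\langle Ty,y\rangle,\qquad\partial\bar\partial S=\|Ty\|^2+\|T^*y\|^2 .
\]
Together with (\ref{Ricci}) this gives (ii).

Put $\beta_j=\langle Ty^{j+1},y^j\rangle=\langle y^{j+1},T^*y^j\rangle$. Applying the Cauchy--Schwarz inequality to both expressions, we get
\[
|\beta_j|^2\le\frac{q_jq_{j+1}}{q_j+q_{j+1}}\big(\|Ty^{j+1}\|^2+\|T^*y^j\|^2\big),
\]
where $0/0=0$. Hence $|\partial S|^2\le Q\,\partial\bar\partial S$ with $Q=\sum_jq_jq_{j+1}/(q_j+q_{j+1})$. On the one hand, $Q\le q_{-2}+q_{-1}+q_1+q_2\le S+S^2/4$. On the other hand, the path with five vertices has spectral radius $\sqrt3$, so
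\[
Q\le\frac12\sum_j\sqrt{q_jq_{j+1}}\le\frac{\sqrt3}4(b+2S).
\]
For $S>20b$ this is at most $9S/10$.
\end{proof}

\begin{Lemma}\label{Barrier}
Put $t=(20b)^{10}(6R/\varepsilon)^9$. There is a function $\psi$ on $D$, depending only on $S$, such that $\omega+dd^c\psi\ge0$, such that $\psi=0$ where $S\ge t$, and such that $\psi$ has Lelong number at least $2R$ at every point of $Z_g$.
\end{Lemma}

\begin{proof}
Put $p(S)=1/S+1/4$ for $S\le20b$ and $p(S)=p(20b)(S/20b)^{-10/9}$ for $S\ge20b$. Then $p+\kappa p'=0$. Since $p(20b)\le1$, we also have $2Rp(t)\le\varepsilon/3t$. Let $f$ vanish on $[t,\infty)$ and have derivative $2R(p-p(t))$ on $(0,t]$. Put $\psi=f(S)$. It is of class $C^{1,1}$ outside $Z_g$. As $f''\le0$, Lemma \ref{Displacement} gives almost everywhere on $\{0<S<t\}$
\[
dd^c\psi\ge(f'+\kappa f'')\,dd^cS=-2Rp(t)\,dd^cS\ge-\omega .
\]
Near $Z_g$ we have $\psi=2R\log S+O(1)$, and locally $S=O(\mathrm{dist}(\cdot,Z_g)^2)$. So $\psi$ extends across $Z_g$ with the required Lelong numbers.
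\end{proof}

\begin{Lemma}\label{Expand}
For $s\ge1$ let $\Phi_s:D\setminus Z_g\to D$ move each point by the distance $s$ away from $Z_g$ along the normal geodesic. Then $\Phi_s$ is injective and its Jacobian is at least $e^{c_1ns}$, for an absolute constant $c_1>0$.
\end{Lemma}

\begin{proof}
Since $D$ has non-positive curvature, the normal exponential map of $Z_g$ is a diffeomorphism and the distance to $Z_g$ is convex. Let $v$ be its gradient and $H\ge0$ its Hessian. Let $\cR\ge0$ be minus the Jacobi operator of $v$, which is parallel along the geodesic. In a parallel frame
\[
d\Phi_s=\cosh(s\sqrt\cR)\Big(1+\frac{\tanh(s\sqrt\cR)}{\sqrt\cR}H\Big).
\]
The second factor has determinant at least $1$. The eigenvalues $\lambda$ of $\sqrt\cR$ lie in $[0,2]$, so $\log\cosh(s\lambda)\ge s\log\cosh\lambda\ge s\lambda^2/4$. By (\ref{Ricci}), $\sum\lambda^2\ge cn$.
\end{proof}

\subsection{Proof of the criterion}\label{SecProofCriterion}
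Let $t$ be as in Lemma \ref{Barrier} and put $T_g=\{S_g\le t\}$. Choose $C_1$ so that $M\ge3e^{4s}t$. By Lemma \ref{Displacement} (i), we have $S_g\le M$ on the $s$-neighborhood of $T_g$. So by (b) the family $(T_g)_{g\in\cG}$ is locally finite. As $\Gamma_1$ is cocompact, the centralizer $\Gamma_g\subset\Gamma_1$ of $g$ acts cocompactly on $T_g$.

\medskip\noindent
{\bf Claim:} The group $\Gamma'$ can be chosen so that $\Gamma'_g\backslash T_g\to X'$ is injective for all $g\in\cG$, where $\Gamma'_g=\Gamma'\cap\Gamma_g$.

\medskip\noindent
{\it Proof of the claim.} It suffices to treat one $g$. Up to conjugation by $\Gamma_g$, there are only finitely many conjugates $g_i\ne g$ whose tube meets $T_g$. The group generated by $g$ and by the lifts of $\Gamma_1$ to $G(\Qb)$ is finitely generated and linear. By Malcev's theorem it has a finite quotient in which all $g_i$ differ from $g$. Choose $\Gamma'$ inside the image in $\Gamma_1$ of the lifts which die in this quotient. If $\delta\in\Gamma'$ and $\delta T_g$ meets $T_g$, then $\delta g\delta^{-1}$ cannot be $\Gamma_g$-conjugate to any $g_i$. So it equals $g$. \hfill(Claim) $\Box$

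\medskip
The potential of Lemma \ref{Barrier} now descends to $X'$. We obtain a closed positive current $\Theta\in c_1(K)$ which equals $\omega$ outside the image of $T_g$, and which has Lelong number at least $2R$ along the submanifold $\Gamma'_g\backslash Z_g$. Let $\mu$ be the blow-up of this submanifold, with exceptional divisor $E$. Then $\mu^*\Theta-2R[E]$ is positive.

By Boucksom's theorem \cite[Thm.\ 1.2]{Bou}, the volume of a line bundle is at least the integral of the top power of the absolutely continuous part of any closed positive current in its class. Hence the sections vanishing to order $2Rm$ along $Z_g$ have codimension at most
\[
\frac{m^N}{N!}\big(\vol(\Gamma'_g\backslash T_g)+o(1)\big)
\]
in $H^0(X',mK)$, where volumes are measured with $\omega^N$. By Lemma \ref{Expand}, unfolding and (b),
\begin{align*}
\sum_{g\in\cG/\Gamma'}\vol(\Gamma'_g\backslash T_g)
&\le e^{-c_1ns}\sum_{g\in\cG/\Gamma'}\vol\big(\Gamma'_g\backslash\{S_g\le M\}\big)\\
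&=e^{-c_1ns}\int_{X'}|\cG(x,M)|\,\omega^N<\vol(X').
\end{align*}
The sum is finite, and $h^0(X',mK)\sim\vol(X')m^N/N!$. So for large $m$ some non-zero section vanishes to order $2Rm$ along all $Z_g$. By (a) and Lemma \ref{ReidTai}, $X$ is of general type. \hfill$\Box$

\section{Counting elliptic elements}\label{SecCount}

There are finitely many conjugacy classes of junior elements. If there are none, Lemma \ref{ReidTai} applies with any non-zero $f$, so we assume that there are some. We verify the hypotheses of Theorem \ref{Criterion} first when $n$ is much larger than $d$. In the opposite case we treat elements of large and of bounded order separately.

\subsection{Fields of small degree}

\begin{Prop}\label{SmallDegree}
There are absolute constants $\beta\ge1$ and $n_0$ such that $X$ is of general type if $n>d^\beta$ and $n\ge n_0$.
\end{Prop}

\begin{proof}
We may assume that we are in the classical case. Let $\gamma$ be junior and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of a lift at an indefinite embedding $\tau$.

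\medskip\noindent
{\bf Claim:} All but at most $\rho=\lceil Cd^6\rceil$ of the $\lambda_i$ are equal.

\medskip\noindent
{\it Proof of the claim.} Let $\zeta$ be a root of unity of order $r>1$. Its conjugates over $\tau(L)$ form an orbit of a subgroup of index at most $2d$ in $(\ZZ/r\ZZ)^*$. Gauss sums have absolute value at most $\sqrt r$, so the mean of these conjugates has absolute value at most $2d\sqrt r/\varphi(r)$. This is at most $1/2$ if $r\ge Cd^3$. If $r<Cd^3$, every conjugate has distance at least $c/d^3$ from $1$. In both cases the mean of $|1-\zeta'|^2$ over the conjugates $\zeta'$ is at least $c/d^6$.

The quotients $\lambda_i/\lambda_j$ are the eigenvalues of $\gamma$ on $\cA$, so they are permuted by the Galois group of $\tau(L)$. By Lemma \ref{Eigen} (ii), $\sum_{i,j}|1-\lambda_i/\lambda_j|^2\le Cn$. Therefore at most $Cd^6n$ pairs $(i,j)$ have $\lambda_i\ne\lambda_j$. \hfill(Claim) $\Box$

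\medskip
For $\beta$ and $n_0$ large we have $n>2\rho$. Let $\cG\subset\cA$ be the set of normalized lifts of all junior elements. Their size is at most $b=4d\rho$. There are at most $(\rho+1)^2$ distinct quotients $\lambda_i/\lambda_j$, so each has degree at most $2d(\rho+1)^2$. Hence all eigenvalues on $\fg$ have order at most some $R\le(2d)^C$, and (a) holds. We take $s=1$, so that $M\le(2d)^C$.

We bound $\cG(x,M)$ by the polynomial method for sets with few distances (cf.\ \cite{DGS}). If $k<d$, put $J=1$. If $k=d$, then Lemma \ref{Eigen} (i) gives $d\le C\log(2d)$, so $d$, $\rho$ and $M$ are bounded, and we put $J=2\rho$. For $g,g'\in\cG(x,M)$ put $w=gg'^{-1}$ and
\[
\Delta(g,g')=\sum_{j=1}^J\mathrm{Tr}_{L/\QQ}\,|\tr(w^j)-n|^2 .
\]
By (\ref{Integral}) this is a non-negative integer. Since $\rk(w-1)\le2\rho$, (\ref{OpNorm}) bounds it by an integer $\Delta_0\le(2d)^C$.

It vanishes only for $g=g'$. Indeed, if $k<d$, then $w$ is unitary at a definite embedding, and $\tr w=n$ forces $w=1$. If $k=d$, Newton's identities show that all eigenvalues of $w$ are $1$, and $w$ is semisimple.

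For fixed $g'$, the function $g\mapsto\prod_{l=1}^{\Delta_0}(\Delta(g,g')-l)$ is a polynomial of degree at most $2J\Delta_0$ on the $\QQ$-vector space $\cA$. On $\cG(x,M)$ it is non-zero exactly at $g'$. So these polynomials are linearly independent, and
\[
|\cG(x,M)|\le(2dn^2+1)^{2J\Delta_0}\le\exp\big((2d)^C\log n\big).
\]
This is less than $e^{c_1n}$ if $\beta$ and $n_0$ are large.
\end{proof}

\subsection{Elements of large order}
For $\delta\in\Qb^*$ let $\nu(\delta)$ be the mean of $\log|\tau(\delta)|$ over all embeddings $\tau$. It is non-negative if $\delta$ is integral. If $\zeta\ne1$ is a root of unity of order $q$, then $\nu(1-\zeta)=0$ unless $q$ is a power of a prime $p$. In that case
\begin{equation}\label{Weight}
\nu(1-\zeta)=\frac{\log p}{\varphi(q)}\le\frac{2\log q}q .
\end{equation}

Let $h\in\tG$ have finite order and let $\pi_\lambda$ be its spectral projector for an eigenvalue $\lambda$. Put $\delta_\lambda=\prod_{\lambda'\ne\lambda}(\lambda-\lambda')$, where $\lambda'$ runs over the distinct eigenvalues. Then $\delta_\lambda\pi_\lambda\in\Zb[\tG]$. We call $\pi_\lambda$ \emph{almost integral} if $\nu(\delta_\lambda)\le1/10$.

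\begin{Lemma}\label{Many}
There is an absolute constant $m_0>136$ such that a lift of a junior element with $m\ge m_0$ distinct eigenvalues has at least three almost integral spectral projectors.
\end{Lemma}

\begin{proof}
We are in the classical case. Let $P\subset\QQ/\ZZ$ be the set of the $m$ angles at an indefinite embedding and let $\theta$ be as in Lemma \ref{Eigen} (ii). Let $P_1$ and $P_2$ consist of the angles within $12/m$ and within $m^{-0.9}$ of $\theta$, respectively. Then $|P_1|\ge m/2$ and $|P\setminus P_2|\le6m^{0.9}$, and $P_1\subset P_2$ for large $m$. It suffices to show that
\[
\sum_{\alpha\in P_1}\ \sum_{\alpha'\in P\setminus\{\alpha\}}\nu\big(1-\ee(\alpha-\alpha')\big)=o(m)
\]
uniformly as $m\to\infty$. Only pairs for which $\alpha-\alpha'$ has prime power order $q$ contribute. Put $Q=m^{1.05}$. We use (\ref{Weight}) in three ranges.

$\bullet$ The pairs with $q>Q$ contribute $O(m^{0.95}\log m)$.

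$\bullet$ Given $\alpha'$ and $q$, there are at most $24q/m+1$ choices for $\alpha\in P_1$. So the pairs with $\alpha'\notin P_2$ and $q\le Q$ contribute $O(m^{0.95}\log m)$ as well.

$\bullet$ Join two elements of $P_2$ by an edge if their difference has prime power order $q\le Q$. Then $q\ge m^{0.9}/2$, so an edge contributes $O(m^{-0.9}\log m)$. A common neighbor of $\alpha\ne\alpha'$ gives a decomposition $\alpha-\alpha'=u+v$ into elements of prime power order at most $Q$. If the two primes differ, this is the primary decomposition, which leaves two possibilities. If both equal $p$, then $p$ is determined by $\alpha-\alpha'$, and $|u|\le2m^{-0.9}$ leaves $O(m^{0.15})$ possibilities. Counting paths of length two, we see that there are $O(m^{1.575})$ edges. Their total contribution is $o(m)$.
\end{proof}

From now on put $R=2d^2n^4$ and $b=8dn^2$. We call an elliptic element $g$ \emph{good} if it has the following properties:

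$\bullet$ it has finite order and size at most $b$;

$\bullet$ it has at most $136$ distinct eigenvalues, all of order at most $R$;

$\bullet$ it is a linear combination of $1$ and of some of its own spectral projectors, each of which is an almost integral projector of an element of $\tG$.

\begin{Lemma}\label{Good}
There is an absolute constant $B$ such that for every junior $\gamma$ of order greater than $B$ there is a good element $g$ with $\Fix(\gamma)\subset Z_g$.
\end{Lemma}

\begin{proof}
Choose $Q\ge3$ with $2m_0\log Q/Q\le1/10$ and put $B=Q^{m_0}$. Let $h\in G(\Qb)$ lift $\gamma$. Suppose that $h$ has fewer than $m_0$ distinct eigenvalues. As long as a quotient of two of them has order $q$ with $1<q<Q$, we replace $h$ by $h^q$. Each step lowers the number of distinct eigenvalues, so the total exponent is at most $B$. The resulting $h$ is therefore not scalar, and by (\ref{Weight}) all its spectral projectors are almost integral. In the small case we take $g=h$ and use (\ref{Order}).

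In the classical case, this construction or Lemma \ref{Many} provides an almost integral projector $\pi_\lambda\ne1$ of $h$. For $G=\mathrm{SL}_n$ put $g=1+(i-1)\pi_\lambda$. For $G=\mathrm{O}_n$ or $\mathrm{Sp}_n$ we can choose $\lambda\ne\pm1$. The spectrum of $h$ is stable under inversion, so $\pi_{1/\lambda}$ is almost integral too. Put
\[
g=1+(i-1)\pi_\lambda+(-i-1)\pi_{1/\lambda}.
\]
In both cases $g\in G'$ is a non-scalar polynomial in $h$ with $g^4=1$. For $x\in\Fix(\gamma)$ and $\tau$ indefinite, $\tau(g)$ preserves the Hodge decomposition and the Hodge metric at $x$, so it lies in $K_x$. The automorphism it induces is determined by the place, an eigenspace of $h$ and the sign of $i$. Thus $|\Omega_g|\le2nk$, and $g$ is good.
\end{proof}

\begin{Prop}\label{CountGood}
Let $M\ge R$ and assume $d/k\ge C\log M$. For every $x\in D$ there are at most $R^{2n}$ good elements $g$ with $S_g(x)\le M$.
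\end{Prop}

\begin{proof}
Let $\pi$ and $\pi'$ be almost integral projectors belonging to two such elements, with denominators $\delta$ and $\delta'$. By Lagrange interpolation and (\ref{OpNorm}), their operator norms at $x$ are at most $M^C$ for all indefinite embeddings. At a definite embedding they are orthogonal projectors, so $[\pi,\pi']$ is skew-Hermitian of operator norm at most $1/2$.

If $[\pi,\pi']\neq0$, it therefore has an eigenvalue $z\ne0$. By (\ref{Integral}), $\delta\delta'z$ is integral. Hence
\[
0\le\nu(\delta\delta'z)\le\frac15-\Big(1-\frac kd\Big)\log2+\frac kd\,C\log M,
\]
which is false if the constant in the assumption is large. So all the elements in question commute. They can be diagonalized simultaneously, and each diagonal entry takes at most $R^2$ values.
\end{proof}

\subsection{Elements of bounded order}
Let $\gamma$ be junior of order at most $B$. Each factor of $D$ contributes at least $1/B$ to the age, so $k\le B$. In the classical case, distinct angles of a lift differ by at least $1/B$. By Lemma \ref{Eigen} (ii), all but at most $12B$ eigenvalues are then equal.

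Put $\rho=\max(24B,136)$. If $n>\rho$, we take the normalized lift of $\gamma$. Otherwise we take all its lifts to $G(\Qb)$. Let $\cG_0$ be the set of the elements obtained in this way. They satisfy $\rk(g-1)\le\rho$ and $g^u=1$ for an absolute constant $u$.

We need the following two results. For a finite set $\Xi\subset\GL_m(E)$, $E$ a number field, put
\[
h(\Xi)=\frac1{[E:\QQ]}\sum_v[E_v:\QQ_v]\,\log^+\max_{g\in\Xi}\|g\|_v,\qquad\hat h(\Xi)=\lim_{j\to\infty}\frac{h(\Xi^j)}j .
\]

\begin{Thm}[Breuillard \cite{Br}]\label{Gap}
For every $m$ there is $\varepsilon_m>0$ such that a finite symmetric set $\Xi\subset\GL_m(\Qb)$ with $1\in\Xi$ and $\hat h(\Xi)<\varepsilon_m$ generates a virtually solvable group.
\end{Thm}

\begin{Thm}[Blanksby, Montgomery \cite{BM}]\label{House}
A non-zero algebraic integer of degree $e$ whose conjugates all have absolute value at most $1+(30e^2\log6e)^{-1}$ is a root of unity.
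\end{Thm}

\begin{Prop}\label{CountBounded}
Let $M\ge R$ and assume $d/k\ge C\log M$. Then for every $x\in D$ we have $|\cG_0(x,M)|\le C^n(d\log M)^C$.
\end{Prop}

\begin{proof}
We proceed in three steps.

\medskip\noindent
(a) {\it There is an absolute constant $J$ such that $J$-th powers commute in the group generated by any four elements $g_i$ of $\cG_0(x,M)$.}

This group is unitary at a definite embedding. So it acts faithfully on the sum of the images of the $g_i-1$, which has dimension at most $4\rho$. It is bounded at the finite places and at the definite embeddings. By (\ref{OpNorm}), the set $\Xi=\{1,g_i^{\pm1}\}$ has $\hat h(\Xi)\le(k/d)\log(1+2\sqrt M)$. By Theorem \ref{Gap} the group is virtually solvable.

Its closure $H$ in the unitary group thus has a torus $H^0$ as identity component. Some finite subgroup meets all components of $H$. Multiplying it by the groups of $j!$-torsion points of $H^0$, we get an increasing sequence of finite subgroups with dense union. Now (a) follows from Jordan's theorem.

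\medskip\noindent
(b) {\it The set $\cG_0(x,M)$ is covered by $C^n$ subsets with the following property. The quotients $gg'^{-1}$ of elements of one subset generate a commutative group $\Lambda$, and at most $2\rho$ of the $n$ diagonal characters of $\Lambda$ are non-trivial.}

Fix an embedding into $\CC$. Write each element as $g(y)=1+y'y''$, where $y=(y',y'')\in\CC^{2\rho n}$ is a pair of matrices of formats $n\times\rho$ and $\rho\times n$. Consider the relations
\[
g(y)^u=1,\qquad\big[(g(y_1)g(y_2)^{u-1})^J,\ (g(y_3)g(y_4)^{u-1})^J\big]=0 .
\]
They are polynomial, of degree at most an absolute constant $\delta$ in each argument. Let $Y$ be the zero set of all polynomials of degree at most $\delta$ which vanish at the chosen points $y$. Treating one argument at a time, we see from (a) that the relations hold on $Y$ and $Y^4$. By B\'ezout's theorem, $Y$ has at most $\delta^{2\rho n}$ irreducible components.

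Let $Y_1$ be one of them. A matrix close to $1$ is a polynomial in its $J$-th power. So the matrices $g(y_1)g(y_2)^{-1}$ commute with each other when $(y_1,y_2)$ lies near a point of the diagonal of $Y_1\times Y_1$. By irreducibility they all commute. Triangularize them simultaneously. The diagonal entries are regular functions on $Y_1\times Y_1$, and at each point at most $2\rho$ of them differ from $1$. Hence all but $2\rho$ are identically $1$. This proves (b).

\medskip\noindent
(c) {\it Each of these subsets has at most $(d\log M)^C$ elements.}

The group $\Lambda\subset\tG$ consists of semisimple elements. Their eigenvalues are algebraic integers of degree at most $Cd$. For $n>\rho$ this holds because $\Lambda\subset\cA$ and at most $2\rho$ eigenvalues differ from $1$. For $n\le\rho$ it holds because the quotients of the eigenvalues have bounded degree over $F$ and the determinant is $\pm1$.

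Choose one embedding over each $\sigma\in\Sigma$. This gives at most $2\rho k\le2\rho B$ non-trivial characters $\chi:\Lambda\to\CC^*$. Fix $g'$ in the subset. By (\ref{OpNorm}), the vectors $(\log|\chi(gg'^{-1})|)_\chi$ lie in a cube of side $C\log M$. Divide it into at most $(d\log M)^C$ cubes of side $c/d^3$. If two elements fall into the same small cube, the eigenvalues of their quotient are roots of unity by Theorem \ref{House}. An element of $\Lambda$ is determined by $2\rho$ eigenvalues, and there are at most $(2d)^C$ roots of unity of degree at most $Cd$. This proves (c) and the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Recall that $N\le dn^2$. If $n>d^\beta$ and $N+d$ is large, then $n\ge n_0$, and Proposition \ref{SmallDegree} applies.

So assume $n\le d^\beta$. Then $d$ is large, and $R=2d^2n^4$ and $b=8dn^2$ are at most $d^C$. By (\ref{Order}) and Lemma \ref{Eigen} (i),
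\begin{equation}\label{ManyDefinite}
d/k\ge c\sqrt{d/\log d}.
\end{equation}
For each conjugacy class of junior elements of order greater than $B$, choose a good element as in Lemma \ref{Good}. Let $\cG$ be the union of the $\Gamma_1$-conjugacy classes of these elements and of $\cG_0$. All its members have size at most $b$, and condition (a) of Theorem \ref{Criterion} holds.

Put $s=C_2\log d$ with a constant $C_2$ to be chosen. Then $R\le M\le d^{4C_2+C}$. By (\ref{ManyDefinite}), Propositions \ref{CountGood} and \ref{CountBounded} apply once $d$ is large in terms of $C_2$, and then also $\log M\le d$. They give
\[
|\cG(x,M)|\le R^{2n}+C^n(d\log M)^C\le d^{C_3n}
\]
with an absolute constant $C_3$ which does not depend on $C_2$. Choose $C_2>C_3/c_1$. Then the right hand side is less than $e^{c_1ns}$, so condition (b) holds and $X$ is of general type. \hfill$\Box$

\end{document}
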